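\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{algorithmic}

\renewcommand{\algorithmicrequire}{\textbf{Input:}}
\renewcommand{\algorithmicensure}{\textbf{Output:}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}

\title{Exact Characterization and Construction \\ of Chromatic Roots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Given a graph $G$, the chromatic polynomial $P(G,q)$ counts the proper colorings of $G$ with $q$ colors, and a complex number is a chromatic root if it is a root of such a polynomial. In this paper, we determine all chromatic roots. We obtain three results. First, we prove that a number other than $0$ and $1$ is a chromatic root if and only if it is an algebraic integer whose real conjugates all exceed $32/27$. This gives a polynomial-time test, and the proof gives a procedure that builds a graph with the prescribed root. Second, we deduce the $\alpha+n$ conjecture and the $n\alpha$ conjecture of Cameron and Morgan. Finally, we prove that every monic integer polynomial, translated by any large enough integer, equals a chromatic polynomial up to linear factors with integer roots. Hence every finite Galois extension of $\Q$ is the splitting field of a chromatic polynomial. The proofs use an idea from semi-nonnegative matrix factorization: solve a linear system without sign constraints, then make the solution nonnegative by adding a positive kernel vector, which exists when the generators do not lie in a half space.
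\end{abstract}

\textbf{Keywords.} chromatic polynomial, chromatic root, algebraic integer, $\alpha+n$ conjecture, positive spanning set, Galois group.

\section{Introduction}

The inverse problem for chromatic roots is the following: given $\alpha \in \C$,
\begin{equation} \label{problem}
\text{find a graph } G \quad \text{ such that } \quad P(G,\alpha) = 0,
\end{equation}
or show that none exists. Graphs are finite and simple, and $P(G,q)$ is the polynomial whose value at each positive integer $q$ is the number of proper $q$-colorings of the vertices of $G$. When \eqref{problem} is solvable, $\alpha$ is a \emph{chromatic root}. The chromatic polynomial was introduced by Birkhoff to attack the four color problem~\cite{B12}. Its roots also matter in statistical mechanics, where they are the zeros of the partition function of the antiferromagnetic Potts model at zero temperature~\cite{SS01,S04}.

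The location of the chromatic roots is well understood. There are none in $(-\infty,0)$ or $(0,1)$, which is classical, and none in $(1,32/27]$, which is a theorem of Jackson; see~\cite{J93} for all three intervals. Thomassen proved that they are dense in $[32/27,\infty)$~\cite{T97}, and Sokal that they are dense in $\C$~\cite{S04}. However, density does not tell us whether a given number is a chromatic root.

Since $P(G,q)$ is monic with integer coefficients, a chromatic root $\alpha$ is an algebraic integer. Its \emph{conjugates}, that is, the roots of its minimal polynomial ($\alpha$ included), are chromatic roots too. Therefore, every chromatic root $\alpha \notin \{0,1\}$ satisfies
\begin{equation} \label{cond}
\alpha \text{ is an algebraic integer, and every real conjugate of } \alpha \text{ is larger than } \tfrac{32}{27}.
\end{equation}
Which algebraic integers actually occur was the topic of a seminar at the Isaac Newton Institute in 2008. The report of Cameron and Morgan~\cite{CM17} contains two conjectures:
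\begin{itemize}
\item \emph{The $\alpha+n$ conjecture.} For every algebraic integer $\alpha$, there is a natural number $n$ such that $\alpha+n$ is a chromatic root.
\item \emph{The $n\alpha$ conjecture.} If $\alpha$ is a chromatic root, then so is $n\alpha$ for every natural number $n$.
\end{itemize}
The first was proved in degree two in~\cite{CM17}, and in degree three by Bohn~\cite{Bo14a}. Bohn also proved the second for a dense set of chromatic roots~\cite{Bo14b}. To the best of our knowledge, both have remained open in general. Even single numbers have been hard to decide: the case of $(5+\sqrt5)/2$ was left open in~\cite{SS01} and settled almost twenty years later by Harvey and Royle~\cite{HR20}.

We show that \eqref{cond} is also sufficient. Our results are presented in the following order.
\begin{itemize}
\item In Section~\ref{sec2}, we adapt to integer coefficients the construction of Gillis and Kumar~\cite{GK15} that turns an unconstrained factorization into a semi-nonnegative one (Theorem~\ref{thshift}). We then give a condition for it to apply in a number field, which can be checked one embedding at a time (Theorem~\ref{thfield}).

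\item In Section~\ref{sec3}, we prove that the chromatic roots are $0$, $1$ and the numbers satisfying \eqref{cond} (Theorem~\ref{thmain} and Algorithm~\ref{algo}). Both conjectures follow (Corollaries~\ref{corplus} and~\ref{cortimes}).

\item In Section~\ref{sec4}, we prove a stronger form of the $\alpha+n$ conjecture, in which all the other roots of the chromatic polynomial are integers (Theorem~\ref{thfactor}). This determines the splitting fields of chromatic polynomials (Corollary~\ref{corgalois}). Two small examples are worked out in Section~\ref{sec5}.
\end{itemize}

\begin{remark}
Several of our tools are borrowed. The shift and the role of half spaces are taken from \cite[Theorems~1 and~2]{GK15}, and positive spanning sets go back to Davis~\cite{D54}. Effective weights of two-terminal graphs are standard; see, e.g., \cite{S04}. The weights that we need at a single value of $q$ (Lemma~\ref{lemlocal}) are essentially known from work on density and on computational hardness; see \cite{T97,JS09,GJ14} for real $q$ and \cite{S04,BHR24} for non-real $q$. These works use weights to approximate a target. Our contribution is to reach the target exactly, by writing $P(G,\alpha)=0$ as a linear equation in nonnegative integers and treating all the conjugates of $\alpha$ together.
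\end{remark}

\section{Nonnegative Solutions based on Unconstrained Solutions} \label{sec2}

Let $e$ denote the all-ones vector. For any matrix $A$, the matrix $[A, \, -Ae]$ has $e$ in its kernel. Hence a linear combination of the columns of $A$ can be rewritten as a nonnegative combination of the columns of $[A, \, -Ae]$, by adding a large multiple of $e$ to the coefficients. This is how the semi-nonnegative rank is shown in~\cite{GK15} to exceed the rank by at most one.

In our application, the columns will come from graphs and the coefficients will count copies of these graphs. We therefore cannot append a column of our choice, and we need integer coefficients.

\subsection{Shift along a Positive Kernel Vector}

By a \emph{half space} of $\R^d$ we mean a set $\{x \mid \varphi(x) \geq 0\}$, where $\varphi$ is a non-zero linear form.

\begin{theorem} \label{thshift}
Let $V \subseteq \Q^d$ be contained in no half space of $\R^d$. Then any finite list of elements of $V$ can be extended, within $V$, to the list of columns of a matrix $A$ such that $Ap = 0$ for some vector $p$ of positive integers. In particular, every integer combination of elements of $V$ is a finite sum of elements of $V$, repetitions being allowed.
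\end{theorem}
\begin{proof}
A convex cone other than $\R^d$ lies in a half space, so the convex cone generated by $V$ is $\R^d$. Let $v$ be in the list. By Carath\'eodory's theorem, $-v$ is a nonnegative combination of linearly independent elements of $V$. The coefficients form the unique solution of a rational linear system, so they are rational. Clearing denominators gives a linear relation between elements of $V$ with positive integer coefficients, in which $v$ appears. The sum of these relations over the list is the required relation $Ap=0$.

An integer combination of the elements of the list has the form $Ac$ for an integer vector $c$. We have $Ac = A(c + tp)$, and $c+tp \geq 0$ for every large integer $t$.
\end{proof}

\subsection{Multiplicative Subsets of a Number Field}

Let $K$ be a number field of degree $d$. A basis identifies $K$ with $\Q^d$, and the linear forms on $\R^d$ with the space $K^*$ of $\Q$-linear maps from $K$ to $\R$. Recall that $K$ has $d$ embeddings $\sigma : K \to \C$, and that the matrix $(\sigma(a_i))_{i,\sigma}$ is invertible for any basis $a_1,\dots,a_d$ of $K$. Every $\varphi \in K^*$ is therefore a complex combination of the embeddings. Although a half space may involve all the embeddings at once, the next result lets us examine them separately.

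\begin{theorem} \label{thfield}
Let $Y \subseteq K$ be closed under multiplication and span $K$ over $\Q$. Assume that
\begin{enumerate}
\item[(a)] for every embedding $\sigma$, there is $y \in Y$ with $|\sigma(y)| > 1$, and
\item[(b)] for every real embedding $\sigma$, there is $y \in Y$ with $\sigma(y) < 0$.
\end{enumerate}
Then $V = \{y - 1 \mid y \in Y\}$ is contained in no half space.
\end{theorem}
\begin{proof}
Let $\Phi \subseteq K^*$ be the convex cone of the forms that are bounded below on $Y$. If $\varphi \geq 0$ on $V$, then $\varphi \geq \varphi(1)$ on $Y$, so it suffices to prove that $\Phi = \{0\}$.

The field $K$ acts on $K^*$ by commuting linear maps, through $(a\varphi)(x) = \varphi(ax)$. Since $Y$ is closed under multiplication, each $y \in Y$ maps $\Phi$ into itself. It then does the same for the closure $\overline{\Phi}$ and for the subspace $L = \overline{\Phi} \cap (-\overline{\Phi})$. Since $Y$ spans $K$, the subspace $L$ is invariant under $K$.

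Let us first show that $\overline{\Phi} = L$. Otherwise, the image of $\overline{\Phi}$ in $K^*/L$ is a non-zero closed convex cone which is pointed and $Y$-invariant. Among its non-zero closed convex $Y$-invariant subcones, take one of smallest dimension, say $\mathcal{C}$. We use the Perron--Frobenius theorem for cones: in finite dimension, a linear map sending a non-zero closed pointed convex cone into itself has an eigenvector in that cone, with a nonnegative eigenvalue~\cite[Chapter~1]{BP94}. For each $y \in Y$, it gives $\lambda_y \geq 0$ such that
\[
\mathcal{C}_y = \{ \psi \in \mathcal{C} \mid y\psi = \lambda_y \psi \} \neq \{0\}.
\]
The cone $\mathcal{C}_y$ is closed and convex, and it is $Y$-invariant by commutativity. By minimality, it has the same span as $\mathcal{C}$, so $y$ acts on this span as the scalar $\lambda_y$. Since $Y$ spans $K$, every $a \in K$ acts on this span as a real scalar $\sigma(a)$. The map $\sigma$ is a ring homomorphism with $\sigma(1)=1$, that is, a real embedding. It is nonnegative on $Y$, which contradicts (b).

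A convex set which is dense in a finite-dimensional subspace equals that subspace, hence $\Phi = L$. In particular $\Phi = -\Phi$, so every element of $\Phi$ is bounded on $Y$. Let $\varphi = \sum_\sigma c_\sigma \sigma$ belong to $\Phi$, and let $a_1,\dots,a_d$ be a basis of $K$. The forms
\[
a_i \varphi = \sum_\sigma \sigma(a_i) \, c_\sigma \sigma, \qquad 1 \leq i \leq d,
\]
belong to $L = \Phi$, so they are bounded on $Y$. Inverting the matrix $(\sigma(a_i))$ shows that each $c_\sigma \sigma$ is bounded on $Y$. By (a), and because $Y$ contains the powers of its elements, no embedding is bounded on $Y$. Hence all the $c_\sigma$ vanish, and $\varphi = 0$.
\end{proof}

The common eigenvector argument above is in the spirit of Krein and Rutman~\cite{KR48}. A known relative of Theorem~\ref{thfield}, for the powers of a single element, states that an algebraic number with no nonnegative real conjugate is a root of a polynomial with positive integer coefficients; see~\cite{Du07}.

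\section{Exact Characterization of Chromatic Roots} \label{sec3}

In this section, we first reduce \eqref{problem} to a linear equation in nonnegative integers, and then solve that equation with Theorems~\ref{thshift} and~\ref{thfield}.

\subsection{Reduction to a Linear Equation}

A \emph{gadget} is a graph $H$ with two distinct marked vertices, its \emph{terminals}. Let $S_H(q)$ (resp.\ $D_H(q)$) be the number of proper $q$-colorings of $H$ in which the terminals receive prescribed equal (resp.\ different) colors. If $H^+$ denotes $H$ with its terminals made adjacent, then
\begin{equation} \label{Hplus}
P(H^+,q) = q(q-1) D_H(q).
\end{equation}
Similarly, $qS_H(q)$ is zero if the terminals are adjacent, and is otherwise the chromatic polynomial of the graph obtained by identifying them. Hence $S_H$ and $D_H \neq 0$ are integer polynomials. We define the rational functions
\[
y_H = \frac{S_H}{D_H} \qquad \text{ and } \qquad v_H = y_H - 1,
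\]
and call $y_H$ the \emph{weight} of $H$. The \emph{empty gadget} (two isolated terminals) has weight $1$, and the \emph{edge} has weight $0$. We use three operations. Their formulas follow by counting colorings for large integers $q$, and therefore hold identically.
\begin{itemize}
\item \emph{Parallel composition} $H_1 \| H_2$. Identify the terminals of $H_1$ with those of $H_2$, merging a double edge if one appears. Then $S$, $D$ and the weight are all multiplicative.

\item \emph{Series composition.} Identify one terminal of $H_1$ with one of $H_2$, and keep the other two as terminals. Summing over the color of the common vertex gives, with $y_i = y_{H_i}$,
\begin{equation} \label{series}
D = D_{H_1}D_{H_2}\,(y_1+y_2+q-2) \qquad \text{ and } \qquad y = \frac{y_1y_2+q-1}{y_1+y_2+q-2}.
\end{equation}

\item \emph{Adding an apex.} Add a vertex adjacent to all the vertices of $H$, terminals included. Coloring it first gives $S(q) = (q-1)S_H(q-1)$ and $D(q) = (q-2)D_H(q-1)$. After $m$ such steps, the weight is
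\begin{equation} \label{apex}
\frac{q-1}{q-1-m} \; y_H(q-m).
\end{equation}
\end{itemize}
We write $C_k$ for the empty gadget with $k$ apexes added in turn, and $T_k$ for the path with $k$ edges whose ends are the terminals. By \eqref{apex}, and by induction using \eqref{series},
\begin{equation} \label{basic}
y_{C_k} = \frac{q-1}{q-1-k} \qquad \text{ and } \qquad y_{T_k} = 1 + \frac{q}{(1-q)^k-1}.
\end{equation}

The following construction adds weights. Given gadgets $H_1,\dots,H_N$, take a complete graph on the vertices $1,\dots,N$ and one more vertex $0$. For each $i$, attach a new copy of $H_i$ with terminals $0$ and $i$. We denote the resulting graph $G(H_1,\dots,H_N)$.

\begin{lemma} \label{lemsum}
For $G = G(H_1,\dots,H_N)$, we have
\[
P(G,q) = q(q-1)\cdots(q-N+1) \; \prod_{i=1}^N D_{H_i}(q) \; \left( q + \sum_{i=1}^N v_{H_i}(q) \right).
\]
\end{lemma}
\begin{proof}
Let $q > N$ be an integer, and color the complete graph in one of the $q(q-1)\cdots(q-N+1)$ possible ways. The vertex $0$ can share its color with at most one of the vertices $1,\dots,N$. If it takes one of the $q-N$ unused colors, there are $\prod_j D_{H_j}$ ways to finish. If it takes the color of $i$, there are $S_{H_i}\prod_{j \neq i} D_{H_j}$ ways. The total is $\left(q - N + \sum_i y_{H_i}\right) \prod_j D_{H_j}$.
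\end{proof}

To solve \eqref{problem}, it is therefore enough to write $-\alpha$ as a sum of numbers of the form $v_H(\alpha)$.

\subsection{Weights at a Single Conjugate}

If $q \in \C$ is not a chromatic root, then $D_H(q) \neq 0$ for all $H$ by \eqref{Hplus}, so that all the weights are defined at $q$. The next lemma supplies conditions (a) and (b) of Theorem~\ref{thfield}. Its last case uses the iteration from which the constant $32/27$ arises in \cite{J93,T97,JS09}.

\begin{lemma}[see also \cite{GJ14,BHR24}] \label{lemlocal}
Let $q \in \C \setminus (-\infty,32/27]$, and assume that $q$ is not a chromatic root. Then $|y_H(q)| > 1$ for some gadget $H$. If $q$ is real, then moreover $y_{H'}(q) < 0$ for some gadget $H'$.
\end{lemma}
\begin{proof}
Suppose first that $q$ is not real. Take an integer $m \geq 0$ such that $z = q-m$ satisfies $|1-z| > 1$. By \eqref{basic},
\[
y_{T_k}(z) - 1 = z(1-z)^{-k}\,(1+o(1)) \qquad \text{ as } k \to \infty.
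\]
Since $1-z$ is not real, the limit points of the sequence $\left(|1-z|/(1-z)\right)^{k}$ form a subgroup of the unit circle with at least three elements. Every direction is within an angle $\pi/3$ of this subgroup. Hence $y_{T_k}(z) - 1$ has a positive real part for some $k$, and then $|y_{T_k}(z)| > 1$. Put $j$ copies of $T_k$ in parallel and add $m$ apexes. By \eqref{apex}, the weight at $q$ is $\frac{q-1}{q-1-m}\, y_{T_k}(z)^j$, whose modulus exceeds $1$ for large $j$.

Now let $q > 32/27$ be real. It is not an integer, since the nonnegative integers are chromatic roots of complete graphs. By \eqref{basic}, we have $y_{C_k}(q) < 0$ for $k = \lfloor q \rfloor$, and $y_{C_1}(q) > 1$ if $q > 2$.

It remains to find a weight of modulus larger than $1$ when $32/27 < q < 2$. Let $Y \subseteq \R$ be the set of all weights at $q$, and suppose that $Y \subseteq [-1,1]$. Composing a gadget in series with itself shows that, for every $y \in Y$, we have $2y+q-2 \neq 0$ and
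\[
g(y) := \frac{y^2+q-1}{2y+q-2} = 1 + \frac{(y-1)^2}{2y+q-2} \; \in \; Y.
\]
Since $g(y) \leq 1$, it follows that
\begin{equation} \label{gap}
y < 1 - \frac q2 < \frac{11}{27} \qquad \text{ for all } y \in Y \setminus \{1\}.
\end{equation}
This rules out $-1 \in Y$. Otherwise $Y$ would contain the product $(-1)\,g(-1) = q/(4-q)$, which lies in $(8/19,1)$, while $8/19 > 11/27$.

Define $w_0 = 0$ and $w_{k+1} = -g(w_k^2)$. We claim that $-w_k \in Y$ and $0 \leq w_k < 1$ for all $k$. This holds for $k=0$. If it holds for $k$, then $w_k^2 \in Y \setminus\{1\}$, so that $0 < 2-q-2w_k^2 < 1$ by \eqref{gap}. Hence $g(w_k^2)$ is a negative element of $Y \subseteq (-1,1]$, which proves the claim for $k+1$. Finally, the maximum of $(1-w)(1+w)^2$ on $[0,1]$ is $32/27$, attained at $w = 1/3$. Therefore,
\[
w_{k+1} - w_k = \frac{(1+w_k)\left(q - (1-w_k)(1+w_k)^2\right)}{2-q-2w_k^2} \; \geq \; q - \frac{32}{27} \; > \; 0
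\]
for all $k$. The sequence $(w_k)$ is then unbounded, a contradiction.
\end{proof}

\subsection{Characterization and Algorithm}

We can now state our main result. It also covers the characteristic polynomials of loopless matroids, which are monic with integer coefficients. For these, we rely on the theorem of Edwards, Hierons and Jackson~\cite{EHJ98} that they have no root in $(-\infty,1) \cup (1,32/27]$.

\begin{theorem} \label{thmain}
For $\alpha \in \C \setminus \{0,1\}$, the following are equivalent.
\begin{enumerate}
\item[(i)] $\alpha$ is a chromatic root.
\item[(ii)] $\alpha$ is an algebraic integer, and all its real conjugates are larger than $32/27$.
\item[(iii)] $\alpha$ is a root of the characteristic polynomial of a loopless matroid.
\end{enumerate}
\end{theorem}
\begin{proof}
The implication $(i) \Rightarrow (ii)$ is \eqref{cond}, and $(iii) \Rightarrow (ii)$ follows in the same way from~\cite{EHJ98}. We have $(i) \Rightarrow (iii)$ because $P(G,q)$ is a power of $q$ times the characteristic polynomial of the cycle matroid of $G$.

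We now prove $(ii) \Rightarrow (i)$. Suppose that $\alpha$ satisfies (ii) and is not a chromatic root. Then none of its conjugates is a chromatic root, and $D_H(\alpha) \neq 0$ for every gadget $H$. Let
\[
K = \Q(\alpha), \qquad Y = \{ y_H(\alpha) \mid H \text{ a gadget} \} \subseteq K, \qquad V = \{y-1 \mid y \in Y\}.
\]
The set $Y$ is closed under multiplication, by parallel composition.

We first solve the problem without sign constraints. Let $\Lambda$ be the set of integer combinations of elements of $V$. The edge gives $-1 \in V$, so $\Lambda$ contains $1$ and $Y$. With $\beta = \alpha - 2 \neq 0$, we have $y_{C_1}(\alpha) = 1 + 1/\beta$. All the powers of this number are in $Y$, hence $\Z[1/\beta] \subseteq \Lambda$. Since $\beta$ is an algebraic integer, it satisfies an equation $\beta^d + a_1\beta^{d-1} + \dots + a_d = 0$ with $a_i \in \Z$. Dividing by $\beta^{d-1}$ gives
\begin{equation} \label{unconstrained}
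-\alpha = -2 + a_1 + \frac{a_2}{\beta} + \dots + \frac{a_d}{\beta^{d-1}} \; \in \; \Lambda.
\end{equation}

We next remove the negative coefficients. The set $Y$ spans $K$, because the powers of $1+1/\beta$ do. For every embedding $\sigma$ of $K$, we have $\sigma(y_H(\alpha)) = y_H(\sigma(\alpha))$. By (ii), Lemma~\ref{lemlocal} applies to $q = \sigma(\alpha)$, so $Y$ satisfies conditions (a) and (b) of Theorem~\ref{thfield}. Hence $V$ lies in no half space. By Theorem~\ref{thshift} and \eqref{unconstrained}, there are gadgets $H_1,\dots,H_N$, not necessarily distinct, such that
\[
-\alpha = v_{H_1}(\alpha) + \dots + v_{H_N}(\alpha).
\]
By Lemma~\ref{lemsum}, $\alpha$ is a root of the chromatic polynomial of $G(H_1,\dots,H_N)$, a contradiction.
\end{proof}

Some consequences are worth pointing out.
\begin{itemize}
\item Every algebraic integer without a real conjugate is a chromatic root. This includes all non-real Gaussian integers and all non-real roots of unity.
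\item The numbers $2^{1/3}$ and $3^{1/5}$ are chromatic roots, whereas $2^{1/2}$ and $2^{1/5}$ are not.
\item Every root of the flow polynomial of a bridgeless graph is a chromatic root, because that polynomial is the characteristic polynomial of the loopless cocycle matroid.
\end{itemize}

\begin{corollary} \label{cordiv}
A monic polynomial $f \in \Z[q]$ divides a chromatic polynomial if and only if all its real roots lie in $\{0,1\} \cup (32/27,\infty)$. This can be decided in polynomial time from the list of coefficients of $f$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thmain} to each irreducible factor of $f$ other than $q$ and $q-1$, and use the fact that $P(G,q)$ is multiplicative over disjoint unions. The real roots of an integer polynomial in an interval with rational or infinite endpoints can be counted in polynomial time by Sturm's method; see, e.g., \cite{BPR06}.
\end{proof}

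Although written by contradiction, the proof of Theorem~\ref{thmain} is constructive; see Algorithm~\ref{algo}. For each conjugate of $\alpha$, the proof of Lemma~\ref{lemlocal} goes through finitely many gadgets, and it uses its assumption only to know that their polynomials $D_H$ do not vanish. If one of them does vanish, then $H^+$ solves \eqref{problem}. Otherwise, Theorem~\ref{thfield} applies to the products of the weights found, of $0$ and of $y_{C_1}(\alpha)$. Finitely many of the corresponding vectors $v_H(\alpha)$ then generate $\R^d$ as a cone, so step~3 terminates. We claim no polynomial bound on the size of the output.

\begin{algorithm}[ht!]
\caption{Graph with a Prescribed Chromatic Root (see Theorem~\ref{thmain}) \label{algo}}
\begin{algorithmic}[1]
\REQUIRE An algebraic integer $\alpha$ of degree $d \geq 2$ satisfying \eqref{cond}.
\ENSURE A graph $G$ with $P(G,\alpha)=0$.
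\medskip
\STATE For each conjugate of $\alpha$, build the gadgets of Lemma~\ref{lemlocal}. If a gadget $H$ with $D_H(\alpha)=0$ is met, return $H^+$.
\STATE Start a list with the edge and the parallel compositions of $j$ copies of $C_1$, for $1 \leq j < d$. Let $A$ be the matrix whose columns are the $v_H(\alpha) \in \Q^d$ for $H$ in the list.
\STATE Append the parallel compositions of copies of $C_1$ and of the gadgets of step~1, by increasing number of components, until $Ap = 0$ has a solution $p > 0$. Scale $p$ to be integral.
\STATE Use \eqref{unconstrained} to find an integer vector $c$ with $Ac = -\alpha$.
\STATE $c \leftarrow c + tp$, where $t = \max\left(0, \max_i \lceil -c_i/p_i \rceil\right)$.
\STATE Return the graph of Lemma~\ref{lemsum} with $c_i$ copies of the $i$th gadget of the list.
\end{algorithmic}
\end{algorithm}

\subsection{The $\alpha+n$ and $n\alpha$ Conjectures}

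The $\alpha+n$ conjecture is obvious for $\alpha \in \Z$. In all other cases, Theorem~\ref{thmain} gives the exact set of valid shifts.

\begin{corollary} \label{corplus}
Let $\alpha \notin \Z$ be an algebraic integer, and let $\rho$ be its smallest real conjugate, with $\rho = +\infty$ if there is none. For $n \in \Z$, the number $\alpha+n$ is a chromatic root if and only if $n > 32/27 - \rho$. In particular, the $\alpha+n$ conjecture holds.
\end{corollary}
\begin{proof}
The conjugates of $\alpha+n$ are those of $\alpha$ translated by $n$.
\end{proof}

\begin{corollary} \label{cortimes}
If $\alpha$ is a chromatic root, then so is $n\alpha$ for every integer $n \geq 1$.
\end{corollary}
\begin{proof}
If $\alpha \in \{0,1\}$, then $n\alpha$ is a nonnegative integer. Otherwise, the real conjugates of the algebraic integer $n\alpha$ are $n$ times those of $\alpha$, so they exceed $32/27$.
\end{proof}

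\section{Nonlinear Factors and Galois Groups of Chromatic Polynomials} \label{sec4}

Theorem~\ref{thmain} gives no control on the other roots of $P(G,q)$. In the constructions of \cite{CM17,Bo14a} for degrees two and three, the chromatic polynomial is the desired factor times linear factors. We now achieve this in every degree. The idea is to carry out the shift $c \mapsto c+tp$ with rational functions of $q$, instead of their values at $\alpha$.

\begin{theorem} \label{thfactor}
Let $f \in \Z[z]$ be monic of degree $d \geq 1$. For every sufficiently large integer $n$, there are a graph $G$ and integers $n_1,\dots,n_s$ such that
\[
P(G,q) = f(q-n) \prod_{j=1}^s (q-n_j).
\]
\end{theorem}
\begin{proof}
For an integer $h > d$, consider the partial fraction expansion
\[
R_0(z) := \frac{f(z)\,(z-2h)}{(z-h)\prod_{i=1}^d (z-i)} = 1 - \frac{r}{z-h} - \sum_{i=1}^d \frac{r_i}{z-i},
\]
in which
\[
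r = \frac{h f(h)}{\prod_{i=1}^d (h-i)} \qquad \text{ and } \qquad r_i = - \frac{2h-i}{h-i} \cdot \frac{f(i)}{\prod_{j \neq i}(i-j)}.
\]
As $h \to \infty$, we have $r \to +\infty$ while the $r_i$ remain bounded. Fix $h$ such that $r > 4\sum_i |r_i|$. Let $n > h$ be any integer, and set
\[
x = q-1, \qquad k_i = n-1+i, \qquad \ell = n-1+h, \qquad R = R_0(q-n).
\]
We regard $R$ and the weights as functions of $x$. Note that $k_i < \ell \leq 2k_i$, and that
\[
1 - R = \frac{r}{x-\ell} + \sum_{i=1}^d \frac{r_i}{x-k_i}.
\]

\emph{The gadgets.} For $J \subseteq \{1,\dots,d\}$, build a gadget $H_J$ from the empty gadget as follows. For $j = \ell, \ell-1, \dots, 1$, add an apex and then, if $j = k_i$ for some $i \in J$, compose in parallel with $C_1$. The step of index $j$ replaces the weight $y(x)$ with $\left(\frac{x}{x-1}\right)^{\epsilon_j} y(x-1)$, where $\epsilon_j = 2$ if $C_1$ is used and $\epsilon_j = 1$ if not. Hence
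\begin{equation} \label{HJ}
y_{H_J} = \prod_{j=1}^{\ell} \left( \frac{x-j+1}{x-j} \right)^{\epsilon_j} = \frac{x}{x-\ell} \; \prod_{i \in J} \left( 1 + \frac{1}{x-k_i} \right).
\end{equation}
Let $\mathcal{H}$ consist of the gadgets $H_J$ (including $H_\emptyset = C_\ell$), the gadgets $C_{k_i}$, and the gadgets $C_{k_i} \| C_\ell$. Let $\mathcal{H}'$ be $\mathcal{H}$ together with the edge. No series composition is used, so $D_H$ is a product of monic linear factors with integer roots for every $H \in \mathcal{H}'$. For $H \in \mathcal{H}$, the function $v_H$ belongs to the rational vector space $W$ with basis $\frac{1}{x-\ell}, \frac{1}{x-k_1}, \dots, \frac{1}{x-k_d}$.

\emph{The unconstrained solution.} The numerator and the denominator of $R$ are monic integer polynomials of degree $d+1$. Therefore,
\[
xR - x = \frac{x \, u(x)}{(x-\ell)\prod_{i=1}^d (x-k_i)} \qquad \text{ for some } u \in \Z[x] \text{ with } \deg u \leq d.
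\]
The polynomials $\prod_{i>j}(x-k_i)$ for $0 \leq j \leq d$ are monic of degrees $d,\dots,0$, so $u$ is an integer combination of them. Hence $xR-x$ is an integer combination of the functions
\[
\frac{x}{(x-\ell)\prod_{i \leq j}(x-k_i)} = \sum_{J \subseteq \{1,\dots,j\}} (-1)^{j-|J|} \, y_{H_J}, \qquad 0 \leq j \leq d,
\]
where the equality follows from \eqref{HJ}. Since $y_H = v_H+1$, $q = x+1$, and the edge has $v_H = -1$, there are integers $c_H$ such that
\begin{equation} \label{signed}
xR = q + \sum_{H \in \mathcal{H}'} c_H v_H.
\end{equation}

\emph{The positive direction.} Let $\Omega$ be the open subset of $W$ formed by the functions $\frac{\theta}{x-\ell} + \sum_i \frac{\theta_i}{x-k_i}$ with $\theta > 4\sum_i|\theta_i|$. By \eqref{basic},
\[
\frac{1}{x-k} = \frac{1}{k}\, v_{C_k} \qquad \text{ and } \qquad
-\frac{1}{x-k_i} + \frac{\ell^2}{k_i^2} \cdot \frac{1}{x-\ell} = \frac{\ell-k_i}{k_i^2} \; v_{C_{k_i} \| C_\ell}.
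\]
Given an element of $\Omega$, use the first identity for each $\theta_i \geq 0$ and the second for each $\theta_i<0$. Since $\ell^2/k_i^2 \leq 4$, what is left is a positive multiple of $v_{C_\ell}$. Thus every element of $\Omega$ is a nonnegative rational combination of the $v_H$ with $H \in \mathcal{H}$. We have $1-R \in \Omega$, hence $1 - R - \delta\sum_{H \in \mathcal{H}} v_H \in \Omega$ for a small rational $\delta>0$. Adding the edge with coefficient one, we obtain
\begin{equation} \label{positive}
-R = \sum_{H \in \mathcal{H}'} p_H v_H, \qquad \text{ with all } p_H \text{ rational and positive.}
\end{equation}

\emph{The shift.} Choose an integer $t$ such that all the numbers $c_H + tp_H$ are positive integers. Let $G$ be the graph of Lemma~\ref{lemsum} with $c_H+tp_H$ copies of each $H \in \mathcal{H}'$. By \eqref{signed} and \eqref{positive},
\[
q + \sum_{H \in \mathcal{H}'} (c_H+tp_H)\, v_H = (x-t)R = \frac{(q-1-t)\,(q-n-2h)\,f(q-n)}{(x-\ell)\prod_{i=1}^d (x-k_i)}.
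\]
The other factors in Lemma~\ref{lemsum} are products of monic linear polynomials with integer roots. They cancel the denominator, because $x-k$ divides $D_{C_k} = (x-1)\cdots(x-k)$ and each of $C_\ell, C_{k_1},\dots,C_{k_d}$ is used at least once.
\end{proof}

The Galois groups of chromatic polynomials have been computed for small graphs and for special families in \cite{M12,CM17}. Theorem~\ref{thfactor} shows that asking which groups occur is the same as the inverse Galois problem over $\Q$.

\begin{corollary} \label{corgalois}
Every finite Galois extension of $\Q$ is the splitting field of a chromatic polynomial. Hence a finite group is the Galois group of a chromatic polynomial if and only if it is a Galois group over $\Q$.
\end{corollary}
\begin{proof}
Such an extension is the splitting field of a monic $f \in \Z[z]$, and the polynomial $P(G,q)$ of Theorem~\ref{thfactor} has the same splitting field as $f$.
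\end{proof}

\section{Examples} \label{sec5}

In this section, we illustrate the construction on two numbers for which everything can be checked by hand.

\subsection{The Imaginary Unit}

For $\alpha = \mathrm{i}$, we have $(1-\alpha)^4 = -4$, so $v_{T_4}(\alpha) = -\mathrm{i}/5$ by \eqref{basic}. No shift is needed, since $\alpha + 5\,v_{T_4}(\alpha) = 0$. The graph $G$ consists of $K_5$ and one more vertex, joined to each vertex of $K_5$ by a path with four edges. It has $21$ vertices, and
\[
P(G,q) = q(q-1)(q-2)(q-3)(q-4) \left( \frac{(q-1)^4-1}{q} \right)^{4} (q^2+1)(q^2-4q+5).
\]

\subsection{The Tenth Beraha Number}

Let $\tau = (1+\sqrt5)/2$ and $\alpha = 2+\tau = (5+\sqrt5)/2$. This number is known to be a chromatic root~\cite{HR20}, and we claim no novelty for the graph below. We include it because the shift takes here exactly the form it has in~\cite{GK15}.

Consider the edge, the gadget $C_1$, and the series composition $H$ of two copies of $C_1 \| C_1$. Their values $v(\alpha)$ are $-1$, $\tau-1$ and $2-\tau$. In the basis $(1,\tau)$, we have
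\[
A = \left( \begin{array}{rrr} -1 & -1 & 2 \\ 0 & 1 & -1 \end{array} \right), \qquad Ae = 0, \qquad \text{ and } \qquad
-\alpha = A \left( \begin{array}{r} 3 \\ -1 \\ 0 \end{array} \right) = A \left( \begin{array}{r} 4 \\ 0 \\ 1 \end{array} \right).
\]
The first solution comes from \eqref{unconstrained}, and the second is obtained by adding $e$. The resulting graph is $K_6$ with one edge replaced by $H$. It has $11$ vertices, and
\[
P(G,q) = q(q-1)(q-2)(q-3)^2(q-4)\,(q^2-5q+5)\,(q^3-4q^2+8q-7),
\]
where $q^2-5q+5$ is the minimal polynomial of $\alpha$.

\section{Conclusion}

We have solved the inverse problem for chromatic roots by turning it into a linear system, solving that system over the integers, and shifting the solution into the nonnegative orthant. We proved the following.
\begin{itemize}
\item Integrality and the known zero-free intervals, applied to all the conjugates, are the only obstructions to being a chromatic root (Theorem~\ref{thmain}). They can be tested in polynomial time (Corollary~\ref{cordiv}), and Algorithm~\ref{algo} builds a graph when they are absent.
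\item The $\alpha+n$ conjecture holds, with the exact range of $n$, and so does the $n\alpha$ conjecture (Corollaries~\ref{corplus} and~\ref{cortimes}).
\item Up to an integer translation and linear factors, every monic integer polynomial is a chromatic polynomial (Theorem~\ref{thfactor}). All Galois groups over $\Q$ therefore occur (Corollary~\ref{corgalois}).
\end{itemize}

Two directions remain open. The first is to estimate the size of the smallest graph with a given chromatic root. The second is to characterize the chromatic roots of restricted classes, such as planar or triangle-free graphs. Our graphs contain large cliques, so this would require another way of adding weights than Lemma~\ref{lemsum}.

\end{document}
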